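\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
{\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}}
{\theoremstyle{definition}\newtheorem{remark}[theorem]{Remark}}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\K{{\mathbb K}}
\def\epsilon{\varepsilon}
\def\kappa{\varkappa}
\def\phi{\varphi}
\def\leq{\leqslant}
\def\geq{\geqslant}

\title{Generic quadratic algebras and the Anick conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider quadratic algebras with $n$ generators and $d$ relations over an infinite field. Anick conjectured that the Hilbert series of a generic algebra of this kind equals the Golod--Shafarevich lower bound, and proved this for $d\leq n^2/4$ and for $d\geq n^2/2$. Iyudu and Shkarin extended the second range to $d\geq 4(n^2+n)/9$. We prove the conjecture for all $d\geq n^2/4+Cn$, where $C$ is an absolute constant.

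Further, we study the version of the problem in which the relations may depend on their position in a word. We settle it for all $d$ and all sufficiently large $n$. This gives the exact number of zero energy states of a generic qudit chain of large local dimension, as predicted by Movassagh, Farhi, Goldstone, Nagaj, Osborne and Shor.
\end{abstract}

\tableofcontents

\section{Introduction}\label{s1}

The Golod--Shafarevich theorem \cite{gosh} bounds the size of an algebra from below in terms of the numbers of its generators and relations. It led to the first infinite class field towers and the first finitely generated infinite torsion groups. Whether the bound is attained is a basic question already for quadratic algebras, see \cite[Chapter~6]{popo}.

Throughout the paper $\K$ is an infinite field, $V$ is a vector space over $\K$ with a basis $v_1,\dots,v_n$, and $V^m$ is its $m^{\rm th}$ tensor power. A $d$-dimensional subspace $R\subseteq V^2$ defines a {\it quadratic algebra} $A$, the quotient of the tensor algebra of $V$ by the ideal generated by $R$. Its {\it Hilbert series} is $H_A(t)=\sum_m(\dim A_m)t^m$. For a real power series $f$, let $|f|$ be obtained from $f$ by deleting the first term with a non-positive coefficient and all later terms. The Golod--Shafarevich bound is the coefficientwise inequality
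\begin{equation}\label{gs}
H_A(t)\geq\bigl|(1-nt+dt^2)^{-1}\bigr|.
\end{equation}

Anick \cite{ani2,ani1} conjectured that for every $n$ and every $d\leq n^2$ there is an algebra for which (\ref{gs}) is an equality. He proved that, over any field,
\begin{equation}\label{anick}
\text{equality in (\ref{gs}) is attained if $d\leq n^2/4$ or $d\geq n^2/2$.}
\end{equation}
Between these ranges the right-hand side of (\ref{gs}) is a polynomial, whose degree can be of order $n$. Iyudu and Shkarin \cite{na} proved the conjecture over infinite fields for $d\geq 4(n^2+n)/9$. Other work addresses the degree of $H_A$ rather than all its coefficients. Wisliceny \cite{wis} constructed finite dimensional algebras with about $(n^2+2n)/4$ relations, and this was lowered in \cite{semi} to the first integer above $(n^2+n)/4$. In \cite{asy} it is shown that the number of relations which (\ref{gs}) requires for $A_q=0$ is correct up to an error of order $n$. In \cite{five} this error is removed for $q=5$.

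Our main result is the following.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. If $n^2/4+Cn\leq d\leq n^2$, then for every $R$ from a non-empty Zariski open set of $d$-dimensional subspaces of $V^2$,
$$
H_A(t)=\bigl|(1-nt+dt^2)^{-1}\bigr|.
$$
\end{theorem}

We stress that this falls short of the full conjecture: the values $n^2/4<d<n^2/4+Cn$ are not covered. The gap disappears for large $n$ if one allows the relations to vary along a word, as they do in a quadratic ${\mathbb Z}$-algebra. For $d$-dimensional subspaces $R_1,\dots,R_{m-1}$ of $V^2$, put
\begin{equation}\label{am}
A_m=V^m\Big/\sum_{p=1}^{m-1}V^{p-1}R_pV^{m-p-1}.
\end{equation}

\begin{theorem}\label{chain}
There is an absolute constant $n_0$ with the following property. Let $n\geq n_0$, $0\leq d\leq n^2$ and $m\geq2$. Then for every $(R_1,\dots,R_{m-1})$ from a non-empty Zariski open set, $\dim A_m$ is the coefficient of $t^m$ in $|(1-nt+dt^2)^{-1}|$.
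\end{theorem}

For $\K=\C$, this dimension counts the zero energy states of a chain of $m$ qudits. Movassagh, Farhi, Goldstone, Nagaj, Osborne and Shor \cite{mov} derived the count on the assumption that certain matrices have maximal rank. They justified the assumption for $d\leq n^2/4$.

Our approach resembles in outline the one used by Iyudu and Shkarin \cite{skl} for Sklyanin algebras. They construct a right module one degree at a time and show that a certain normal form of its components reproduces itself. The resulting upper bound is then matched with a lower bound valid for the whole family. In the same paper they show that generic generalized Sklyanin algebras, for which $n=d=3$, attain (\ref{gs}), and they pass from one example to an open set by semicontinuity.

For general $n$ and $d$, the difficulty is that the last of the relevant linear maps acts between spaces of exponentially large and possibly almost equal dimensions. Thus no dimension may be rounded along the way. Our normal form reserves a few generators which allow us to cut a graded component into pieces of any prescribed dimensions, by carrying out binary arithmetic. The main point is that this ability can be passed on to the next degree cheaply. Computations are converted into quadratic relations by the linearization trick of Higman \cite{hig}. Theorem~\ref{main} then follows by a degeneration. The rectangles of monomials used there are similar to the antichains of \cite{asy}.

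We fix the setting in Section~\ref{s2} and prepare the arithmetic in Section~\ref{s3}. Theorem~\ref{chain} is proved in Section~\ref{s4} and Theorem~\ref{main} in Section~\ref{s5}. Section~\ref{s6} contains two corollaries.

\section{General background}\label{s2}

It is convenient to replace the subspaces $R_p$ by linear maps $\rho_p:\K^d\to V^2$, which need not be injective. We define $A_m$ by (\ref{am}), with $R_p$ being the image of $\rho_p$. Thus $A_0=\K$, $A_1=V$, and $A_m$ depends only on $\rho_1,\dots,\rho_{m-1}$. The natural map $A_{m-1}\otimes V\to A_m$ is written as multiplication. A constant sequence of maps gives the components of a quadratic algebra.

If $\rho_p$ sends the $r^{\rm th}$ basis vector to $\sum c_{rij}v_iv_j$, then $A_{p+1}$ is the cokernel of
\begin{equation}\label{del}
\partial_p:A_{p-1}^{\,d}\to A_p\otimes V,\qquad
(\xi_1,\dots,\xi_d)\mapsto\sum_{r,i,j}c_{rij}\,(\xi_rv_i)\otimes v_j.
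\end{equation}
To choose $\rho_p$ is therefore the same as to choose a map of the shape (\ref{del}) with scalars $c_{rij}$.

Write $(1-nt+dt^2)^{-1}=\sum a_mt^m$, and let $k\leq\infty$ be the first index with $a_k\leq0$. For $1\leq p\leq k$ put $s_p=a_p/a_{p-1}$. Then $s_1=n$, and $s_{p+1}=n-d/s_p$ for $p<k$.

\begin{lemma}\label{lower}
For every sequence of maps, $\dim A_m\geq a_m$ for $m<k$. For each $m$, the condition that $\dim A_m$ equals the coefficient of $t^m$ in $|(1-nt+dt^2)^{-1}|$ is Zariski open.
\end{lemma}

\begin{proof}
Let $b_m=\dim A_m$. By (\ref{del}), $b_{p+1}\geq nb_p-db_{p-1}$. Induction gives $b_p/b_{p-1}\geq s_p>0$ for $1\leq p<k$, and hence $b_m\geq a_m$. Next, $b_m$ is the corank of a matrix whose entries are linear in the $c_{rij}$. So the condition that $b_m$ does not exceed a given number is open.
\end{proof}

In view of (\ref{anick}), we assume from now on that $n^2/4<d<n^2/2$. Put $e=d-n^2/4$, so that $e\geq3/4$.

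\begin{lemma}\label{num}
We have $4\leq k<\pi n/\sqrt{2e}<3n$. Moreover,
\begin{itemize}\itemsep=-2pt
\item[\rm(\ref{num}.1)] $s_p-s_{p+1}\geq e/n$ for $1\leq p\leq k-1;$
\item[\rm(\ref{num}.2)] $s_p>n/4$ for $1\leq p\leq k-2$, and $s_p<3n/4$ for $2\leq p\leq k$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $a_3=n^3-2nd>0$, we have $k\geq4$. Define $\psi\in(0,\pi/2)$ by $\cos\psi=n/(2\sqrt d)$. Then
\begin{equation}\label{sine}
a_m=d^{m/2}\,\frac{\sin(m+1)\psi}{\sin\psi}.
\end{equation}
Hence $k<\pi/\psi\leq\pi/\sin\psi=\pi\sqrt{d/e}$, which gives the bound on $k$. Next, $s_p-s_{p+1}=((s_p-n/2)^2+e)/s_p$. Thus the $s_p$ decrease, $s_p\leq n$, and (\ref{num}.1) follows. Finally, $s_{p+1}>0$ forces $s_p>d/n>n/4$, while $s_2=n-d/n<3n/4$.
\end{proof}

We call a sequence $(\rho_1,\dots,\rho_{k-1})$ {\it extremal} if $\dim A_m=a_m$ for $m<k$ and $A_k=0$. By Lemma~\ref{lower}, extremal sequences form a Zariski open set.

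\section{Elementary observations}\label{s3}

Put $L=\lceil\log_2n\rceil+1$ and $H=kL$. All constants implied by $O(\cdot)$ are absolute. Fix pairwise distinct non-zero scalars $\theta_0,\theta_1,\dots$ in $\K$.

\subsection{Ladders and programs}

Let $U$ be a vector space of finite dimension $u\geq1$, and let $h$ be the largest integer with $2^{h+1}-1\leq u$. There is a unique set $S^+\subseteq\{0,\dots,h\}$ such that
$$
u=(2^{h+1}-1)+\sum_{i\in S^+}2^i.
$$

\begin{definition}
A {\it ladder} in $U$ consists of
\begin{itemize}\itemsep=-2pt
\item a decomposition $U=\Lambda\oplus\Lambda^+$, where $\Lambda=Q_0\oplus\dots\oplus Q_h$ and $\dim Q_i=2^i$;
\item isomorphisms $\mu_i:Q_i\oplus Q_i\to Q_{i+1}$ for $0\leq i<h$;
\item an isomorphism $\sigma:\Lambda^+\to\Lambda_{S^+}$, where we write $\Lambda_S=\bigoplus_{i\in S}Q_i$;
\item an integer $h_0$ with $\max(0,h-L)\leq h_0\leq h$.
\end{itemize}
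\end{definition}

We denote by $\pi_S$ the projection of $U$ onto $\Lambda_S$ along $\Lambda^+$ and the remaining $Q_i$. A ladder determines seven operators on $U$, which we call the {\it main gates}. Five of them are given by
\begin{align*}
&\delta\xi=\theta_i\xi&&\text{for $\xi\in Q_i$, $0\leq i\leq h$},\\
&\alpha_1\xi=\mu_i(\xi,0),\quad \alpha_2\xi=\mu_i(0,\xi)&&\text{for $\xi\in Q_i$, $0\leq i<h$},\\
&(\beta_1\xi,\beta_2\xi)=\mu_i^{-1}\xi&&\text{for $\xi\in Q_{i+1}$, $0\leq i<h$}.
\end{align*}
The other two are $\sigma$ and $\tau=\sigma^{-1}$. Each gate is extended by zero to those of the summands $Q_0,\dots,Q_h,\Lambda^+$ on which it has not been defined. Replacing $h$ by $h_0$ in the above display, and extending by zero in the same way, we get five {\it low gates} $\delta^-,\alpha_1^-,\alpha_2^-,\beta_1^-,\beta_2^-$.

A {\it program} with inputs $\xi_1,\dots,\xi_a\in U$ consists of a list of {\it lines}
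$$
\eta_l=\gamma_l(X_l),\qquad l=1,2,\dots,
$$
and a list of outputs. Here $\gamma_l$ is a gate, and $X_l$ is a linear combination, with constant scalar coefficients, of the inputs and of $\eta_1,\dots,\eta_{l-1}$. Each output is such a combination of the inputs and of all the $\eta_l$. A program with $b$ outputs defines a linear map $U^a\to U^b$.

A {\it standard space} is a finite external direct sum of copies of $U$ and of spaces $\Lambda_S$. The latter are called its {\it small} summands. We regard a standard space as a subspace of some $U^a$. A linear map between standard spaces has {\it cost} $(M,N)$ if it is the restriction of a map defined by a program with at most $M$ lines using main gates and at most $N$ lines using low gates. Costs add under composition. Maps given by scalar matrices have cost $(0,0)$.

Since $u\leq2\dim\Lambda$, and every integer between $0$ and $\dim\Lambda$ is the dimension of some $\Lambda_S$,
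\begin{equation}\label{any}
\text{every integer $b\geq0$ is the dimension of some $U^{\lfloor b/u\rfloor}\oplus\Lambda_{S_1}\oplus\Lambda_{S_2}$.}
\end{equation}

For the rest of this section, $U$ carries a ladder and $u\leq n^k$. In particular, $h+1\leq H$.

\subsection{Cheap isomorphisms}

The mutually inverse maps
\begin{equation}\label{enc}
\xi\mapsto(\xi-\tau\sigma\xi,\ \sigma\xi)\quad\text{and}\quad(\xi,\eta)\mapsto\xi+\tau\eta
\end{equation}
identify $U$ with $\Lambda\oplus\Lambda_{S^+}$ at cost $(2,0)$.

\begin{lemma}\label{split}
The map sending $\xi\in\Lambda$ to the list of its components in $Q_0,\dots,Q_h$ has cost $(L,H)$.
\end{lemma}

\begin{proof}
By interpolation, the components with $i\leq h_0$ are linear combinations of $\delta^-\xi,\dots,(\delta^-)^{h_0+1}\xi$. Subtracting them from $\xi$, we get a vector $\xi'$ in the sum of at most $L$ eigenspaces of $\delta$. Its components are linear combinations of $\xi',\delta\xi',\dots,\delta^{L-1}\xi'$.
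\end{proof}

\begin{lemma}\label{iso1}
Let $X$ and $Y$ be standard spaces of the same dimension, each with at most $B$ small summands, where $B\geq1$. Then there is an isomorphism $X\to Y$ such that both it and its inverse have cost $(O(BL),O(BH))$.
\end{lemma}

\begin{proof}
Match as many copies of $U$ in $X$ and $Y$ as possible by identity maps, and discard them. One of the two spaces now has no copy of $U$. Comparing dimensions, we see that the other has at most $B$ copies. After applying (\ref{enc}), both spaces consist of at most $3B$ small summands. Split these by Lemma~\ref{split}; the inverse of the splitting is addition. Each space becomes a sum of copies of the $Q_i$, with at most $3B$ copies for each $i$.

For $i=0,1,\dots,h-1$ in turn, group the copies of $Q_i$ into pairs, leaving at most one unpaired. Replace each pair by a copy of $Q_{i+1}$ using $\mu_i$. By induction there are at most $3B$ pairs at each step. Both $\mu_i$ and $\mu_i^{-1}$ need two lines. We use low gates if $i<h_0$, and main gates for the remaining at most $L$ values of $i$.

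In the end each space has at most one copy of $Q_i$ for every $i<h$, and some copies of $Q_h$. By the uniqueness of binary expansions, the two lists of summands coincide. Compose the reduction of $X$ with the inverse of the reduction of $Y$.
\end{proof}

Note that the cost in Lemma~\ref{iso1} does not depend on the number of copies of $U$. The next lemma allows many small summands, provided that most of them are of two kinds.

\begin{lemma}\label{iso2}
Let $D$ be a standard space of dimension $au$, where $a$ is an integer. Assume that its small summands are at most $n$ copies of $\Lambda_{S_1}$, at most $n$ copies of $\Lambda_{S_2}$, and at most $B\leq n$ others. Then there is an isomorphism $U^a\to D$ of cost
$$
\bigl(O(n+(B+L)L),\ O((B+L)H)\bigr).
$$
\end{lemma}

\begin{proof}
For a set $S$, let $S'=\{i+1:i\in S,\ i<h\}$. The maps
\begin{align*}
(\xi,\eta)&\mapsto(\alpha_1\xi+\alpha_2\eta,\ \xi-\beta_1\alpha_1\xi,\ \eta-\beta_1\alpha_1\eta),\\
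(\zeta,\xi',\eta')&\mapsto(\beta_1\zeta+\xi',\ \beta_2\zeta+\eta')
\end{align*}
are mutually inverse. They identify $\Lambda_S\oplus\Lambda_S$ with $\Lambda_{S'}\oplus Q_h^2$ if $h\in S$, and with $\Lambda_{S'}$ otherwise. Given $b\leq3n$ copies of $\Lambda_S$, apply this to pairs of them, setting one copy aside if $b$ is odd. Repeat with the resulting copies of $\Lambda_{S'}$, and so on. Fewer than $b$ pairs are formed in total. Thus $\Lambda_S^b$ is identified with a sum of copies of $Q_h$ and of $O(L)$ further small summands, at cost $(O(n),0)$ in both directions.

Now match the copies of $U$ in $D$ with copies in $U^a$, and discard them. At most $3n$ copies of $U$ remain in the source. Apply (\ref{enc}) to them. Then apply the procedure above to the copies of $\Lambda$ and of $\Lambda_{S^+}$ in the source, and to the copies of $\Lambda_{S_1}$ and of $\Lambda_{S_2}$ in the target. Each side now consists of copies of $Q_h$ and of $O(B+L)$ other small summands.

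Match and discard as many copies of $Q_h$ as possible. Since every small summand has dimension less than $2\dim Q_h$, only $O(B+L)$ copies remain. Lemma~\ref{iso1} completes the proof.
\end{proof}

\subsection{Passing a ladder to a larger space}

In the next lemma, all costs refer to programs which use the gates of $U$.

\begin{lemma}\label{pass}
Let $W=U^x\oplus\Lambda_{S_1}\oplus\Lambda_{S_2}$, where $x\geq1$ and $\dim W\leq nu$. Then $W$ has a ladder with the following properties$:$
\begin{itemize}\itemsep=-2pt
\item[\rm(\ref{pass}.1)] every main gate of $W$ has cost $(O(L^2),O(LH))$, and every low gate of $W$ has cost $(1,0);$
\item[\rm(\ref{pass}.2)] the kernel of each projection $\pi_S$ of $W$ is the image of an injective map of cost $(O(L^2),O(LH))$, defined on a standard space with $O(L)$ small summands.
\end{itemize}
\end{lemma}

\begin{proof}
Let $h'$ and $T^+$ be determined by $\dim W$ in the same way as $h$ and $S^+$ are determined by $u$. Since $u\leq\dim W\leq nu$, we have $h\leq h'\leq h+L$. For $h<i\leq h'$, use (\ref{any}) to choose a standard space $Z_i$ of dimension $2^i$ with at most two small summands. Put $Z_h=Q_h$ and $T=T^+\cap\{0,\dots,h\}$. The standard space
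\begin{equation}\label{model}
\widetilde W=\Bigl(\Lambda\oplus\bigoplus_{h<i\leq h'}Z_i\Bigr)\oplus\Bigl(\Lambda_T\oplus\bigoplus_{i\in T^+,\ i>h}Z_i\Bigr)
\end{equation}
has the same dimension as $W$ and has $O(L)$ small summands.

We put a ladder on $\widetilde W$. The two brackets in (\ref{model}) play the roles of $\Lambda$ and $\Lambda^+$. The first bracket has the summands $Q_0,\dots,Q_h,Z_{h+1},\dots,Z_{h'}$. For $i<h$ we keep the maps $\mu_i$. For $h\leq i<h'$ we take the isomorphisms $Z_i\oplus Z_i\to Z_{i+1}$ given by Lemma~\ref{iso1}. The new $\sigma$ is the obvious inclusion of the second bracket into the first, and the new $h_0$ is $h$.

Each main gate of $\widetilde W$ is a combination of scalar matrices, of $O(1)$ gates of $U$, of at most one splitting from Lemma~\ref{split}, and of at most $L$ isomorphisms from Lemma~\ref{iso1} with $B\leq4$ or their inverses. Hence it has cost $(O(L^2),O(LH))$.

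Write $\widetilde W=\Lambda\oplus Z$, where $\Lambda$ is the first summand in (\ref{model}). By Lemma~\ref{iso1}, $Z$ is identified with $\Lambda_{S^+}\oplus U^{x-1}\oplus\Lambda_{S_1}\oplus\Lambda_{S_2}$. Combining this with (\ref{enc}), we get an isomorphism $\Theta:\widetilde W\to W$. Both $\Theta$ and $\Theta^{-1}$ have cost $(O(L^2),O(LH))$. We transport the ladder to $W$ by $\Theta$. This proves the first half of (\ref{pass}.1).

The map $\Theta$ embeds $\Lambda$ identically into the first copy of $U$ in $W$. It sends $Z$ onto the sum of the subspace $\Lambda^+$ of this copy and of all other summands of $W$. Therefore the low gates of $W$ act as $\delta,\alpha_1,\alpha_2,\beta_1,\beta_2$ on the first copy of $U$ and vanish on the other summands. This proves the second half of (\ref{pass}.1).

Finally, the kernel of a projection $\pi_S$ of $\widetilde W$ is obtained from (\ref{model}) by shrinking the first summand $\Lambda$ to a small summand and omitting some of the $Z_i$. Restricting $\Theta$ to this kernel, we get (\ref{pass}.2).
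\end{proof}

\section{Proof of Theorem~\ref{chain}}\label{s4}

We construct $\rho_1,\dots,\rho_{k-1}$ one at a time. Let $\kappa$ and $\kappa'$ be positive integers, to be fixed in (\ref{kappa}) below, and put $c=7\kappa+5\kappa'$. We assume that $n$ is large and that
\begin{equation}\label{csmall}
c+2\leq n/20.
\end{equation}
For a space with a ladder, $g_1,\dots,g_c$ denotes the list which contains each main gate $\kappa$ times and each low gate $\kappa'$ times.

Put $x_p=\lfloor s_p\rfloor$ for $1\leq p\leq k-1$, and $x_k=0$. For $2\leq p\leq k-1$, put $c_p=c$ if $s_p\geq n/8$ and $c_p=0$ otherwise. By (\ref{num}.2), $c_p=c$ for $p\leq k-2$. By (\ref{num}.2) and (\ref{csmall}),
\begin{equation}\label{room}
x_p\geq c_p\quad\text{and}\quad n-(x_p+c_p+2)\geq n/5\qquad\text{for $2\leq p\leq k-1$.}
\end{equation}

\subsection{The normal form}

Let $2\leq p\leq k-1$ and $x=x_p$. We say that {\it condition $\Omega(p)$} holds if $\dim A_{p-1}=a_{p-1}$, $\dim A_p=a_p$, and there are a ladder in $U=A_{p-1}$ and sets $S_1,S_2$ such that
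\begin{align}
&\textstyle(\xi_1,\dots,\xi_{x+2})\mapsto\sum_i\xi_iv_i\ \text{ is a bijection }\ U^x\oplus\Lambda_{S_1}\oplus\Lambda_{S_2}\to A_p,\label{om1}\\
&\xi v_{x+i}=(\pi_{S_i}\xi)\,v_{x+i}\quad\text{for $\xi\in U$ and $i=1,2$},\label{om2}\\
&\xi v_{x+2+j}=(g_j\xi)\,v_{x+1-j}\quad\text{for $\xi\in U$ and $1\leq j\leq c_p$}.\label{om3}
\end{align}
Nothing is required of the remaining generators.

Here is the multiplication we aim at in the next degree. Let $1\leq p\leq k-2$ and $x'=x_{p+1}$. Suppose that $W=A_p$ has dimension $a_p$ and carries a ladder, whose data we mark with primes. By (\ref{any}), there are sets $T_1,T_2$ such that
$$
W'=W^{x'}\oplus\Lambda'_{T_1}\oplus\Lambda'_{T_2}
$$
has dimension $a_{p+1}$. Call $v_j$ {\it idle} if $j>x'+c_{p+1}+2$. Define a surjection $\Psi:W\otimes V\to W'$ as follows:
\begin{itemize}\itemsep=-2pt
\item for $j\leq x'$, it sends $w\otimes v_j$ to $w$ in the $j^{\rm th}$ summand;
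\item for $i=1,2$, it sends $w\otimes v_{x'+i}$ to $\pi'_{T_i}w\in\Lambda'_{T_i}$;
\item for $1\leq j\leq c_{p+1}$, it sends $w\otimes v_{x'+2+j}$ to $\Psi(g'_jw\otimes v_{x'+1-j})$;
\item for idle $v_j$, it vanishes on $W\otimes v_j$.
\end{itemize}
Then $\dim\ker\Psi=na_p-a_{p+1}=da_{p-1}$. Moreover, $\ker\Psi$ lies in the sum of the spaces $W\otimes v_j$ with $j>x'-c$. Condition $\Omega(p+1)$ holds as soon as $A_{p+1}$ can be identified with $W'$ so that multiplication by the non-idle generators is given by $\Psi$.

For $p=k-1$ we put $x'=0$, $W'=0$ and $\Psi=0$, and we call all generators idle. In this case $\dim\ker\Psi=na_{k-1}\leq da_{k-2}$. By (\ref{room}), for every $p$ there are at least $n/5$ idle generators.

\subsection{A program for the kernel}

Assume that $\Omega(p)$ holds and that $c_p=c$. We identify $W=A_p$ with a standard space by (\ref{om1}), and give it the ladder from Lemma~\ref{pass}. Then $W\otimes V=W^n$ is a standard space as well. Let $m$ be the number of idle generators. Write
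$$
W\otimes V=G\oplus G',
$$
where $G$ is the sum of the $mx$ summands $Uv_i\otimes v_j$ with $i\leq x$ and $v_j$ idle, and $G'$ is the sum of all other summands. Clearly $G\subseteq\ker\Psi$, and hence $mx\leq d$.

\begin{lemma}\label{kernel}
There is a linear map $\Phi:U^{d-mx}\to G'$ whose image is $G'\cap\ker\Psi$ and whose cost is
$$
\bigl(C_1(n+\kappa L^2+\kappa'),\ C_1\kappa LH\bigr).
$$
Here $C_1$ is an absolute constant, which does not depend on $\kappa$ and $\kappa'$.
\end{lemma}

\begin{proof}
First let $p\leq k-2$. The space $G'\cap\ker\Psi$ has dimension $(d-mx)u$, where $u=\dim U$. It is the direct sum of
\begin{itemize}\itemsep=-2pt
\item the spaces $(\Lambda_{S_1}v_{x+1}\oplus\Lambda_{S_2}v_{x+2})\otimes v_j$ for idle $v_j$;
\item the images of the maps $w\mapsto w\otimes v_{x'+2+j}-g'_jw\otimes v_{x'+1-j}$ for $1\leq j\leq c_{p+1}$;
\item the spaces $\ker\pi'_{T_i}\otimes v_{x'+i}$ for $i=1,2$.
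\end{itemize}
By Lemma~\ref{pass}, it is therefore the image of an injective map of cost
$$
\bigl(O(\kappa L^2+\kappa'),\ O(\kappa LH)\bigr),
$$
defined on a standard space $D$. The small summands of $D$ are at most $n$ copies of each of $\Lambda_{S_1}$ and $\Lambda_{S_2}$, and $O(L)$ others. Compose this map with the isomorphism $U^{d-mx}\to D$ from Lemma~\ref{iso2}.

Now let $p=k-1$. Then $G'=(\Lambda_{S_1}\oplus\Lambda_{S_2})^n$ has dimension at most $(d-mx)u$. By (\ref{any}), there is a standard space $J$ with at most two small summands such that $G'\oplus J$ has dimension $(d-mx)u$. Compose the isomorphism $U^{d-mx}\to G'\oplus J$ from Lemma~\ref{iso2} with the projection onto $G'$.
\end{proof}

We now fix
\begin{equation}\label{kappa}
\kappa=\lceil10C_1\rceil\quad\text{and}\quad\kappa'=\lceil5C_1\kappa LH/n\rceil.
\end{equation}
Since $H=kL<3nL$, we have $\kappa'=O(L^2)$. Hence there is an absolute constant $n_0$ such that, for $n\geq n_0$, the inequality (\ref{csmall}) holds, $\kappa L^2+\kappa'\leq n$, and the number $B=O(L)$ in the above application of Lemma~\ref{iso2} is at most $n$. For such $n$,
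\begin{equation}\label{budget}
\text{$\Phi$ has cost $(\kappa m,\kappa'm)$,}
\end{equation}
because $m\geq n/5$.

\subsection{From a program to relations}

Let $E_p\subseteq V^2$ be the span of the monomials $v_iv_j$ with
\begin{equation}\label{ep}
i\leq x_p+c+2\quad\text{and}\quad j>x_{p+1}-c.
\end{equation}

\begin{lemma}\label{step}
Let $n\geq n_0$, and assume that $\Omega(p)$ holds and that $c_p=c$. Then there is $\rho_p:\K^d\to E_p$ such that $\Omega(p+1)$ holds if $p\leq k-2$, and $A_k=0$ if $p=k-1$.
\end{lemma}

\begin{proof}
Take a program for $\Phi$ as in (\ref{budget}), with inputs $\xi=(\xi_1,\dots,\xi_{d-mx})$ and lines $\eta_l=\gamma_l(X_l)$. It has an output $O_{ij}$ for each summand of $G'$, where $i\leq x+2$ is the position of the summand in $W\otimes v_j$. For $j\leq x'-c$ the corresponding components of $\Phi$ vanish, and we take $O_{ij}=0$.

By (\ref{budget}), we can assign to each line $l$ an index $j(l)$ with $g_{j(l)}=\gamma_l$ and an idle generator $y_l$, in such a way that the pairs $(j(l),y_l)$ are distinct. Then the spaces $Uv_{x+1-j(l)}\otimes y_l$ are distinct summands of $G$.

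Now regard the $\eta_l$ as independent variables in $U$. The $X_l$ and $O_{ij}$ become linear forms in $\xi$ and $\eta$ with scalar coefficients. Introduce one more variable $\zeta_{ij}\in U$ for each summand $Uv_i\otimes v_j$ of $G$ which is not assigned to a line. There are $d$ variables in total. Define $\partial_p:U^d\to W\otimes V$ by
\begin{align*}
\partial_p(\xi,\eta,\zeta)={}&\sum O_{ij}(\xi,\eta)\,v_i\otimes v_j+\sum\zeta_{ij}\,v_i\otimes v_j\\
&+\sum_l\bigl(\eta_l\,v_{x+1-j(l)}-X_l(\xi,\eta)\,v_{x+2+j(l)}\bigr)\otimes y_l.
\end{align*}
This map has the shape (\ref{del}), so it defines $\rho_p$. All monomials involved satisfy (\ref{ep}).

By (\ref{om2}), the first sum lies in $G'$. By (\ref{om3}), the other two sums lie in $G$, and their coordinates are
$$
\zeta_{ij}\quad\text{and}\quad\eta_l-\gamma_l\bigl(X_l(\xi,\eta)\bigr).
$$
Recall that $X_l$ involves only $\xi$ and $\eta_1,\dots,\eta_{l-1}$. Hence, for each fixed $\xi$, these coordinates take every prescribed system of values exactly once. They all vanish precisely when $\zeta=0$ and the $\eta_l$ are the values computed by the program. In that case $\partial_p(\xi,\eta,\zeta)=\Phi(\xi)$.

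Thus the image of $\partial_p$ projects onto $G$, and it meets $G'$ in $G'\cap\ker\Psi$. Consequently, the inclusion of $G'$ in $W\otimes V$ and the map $\Psi$ induce isomorphisms
$$
A_{p+1}\cong G'/(G'\cap\ker\Psi)\cong W'.
$$
Since $G'$ contains $W\otimes v_j$ for every non-idle $v_j$, multiplication by these generators is given by $\Psi$.
\end{proof}

\begin{proposition}\label{ext}
If $n\geq n_0$, there is an extremal sequence with $\rho_p(\K^d)\subseteq E_p$ for $1\leq p\leq k-1$.
\end{proposition}

\begin{proof}
Choose any ladder in $A_1=V$, and let $\Psi:V\otimes V\to W'$ be the corresponding map for $p=1$. Its kernel has dimension $d$ and lies in $E_1$. Let $\rho_1$ be an isomorphism onto this kernel. Then $\Omega(2)$ holds.

Applying Lemma~\ref{step} repeatedly, we obtain $\rho_2,\dots,\rho_{k-2}$ and the conditions $\Omega(3),\dots,\Omega(k-1)$. If $c_{k-1}=c$, one more application gives $A_k=0$. Otherwise $x_{k-1}<n/8$, and so $(x_{k-1}+2)n\leq n^2/4<d$. In this case let $\rho_{k-1}$ map onto the span of all $v_iv_j$ with $i\leq x_{k-1}+2$. By (\ref{om1}), $A_k=0$.
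\end{proof}

Now we can prove Theorem~\ref{chain}. By Lemma~\ref{lower}, it suffices to exhibit one suitable tuple of subspaces. If $d\leq n^2/4$ or $d\geq n^2/2$, a constant tuple is provided by (\ref{anick}). Otherwise take the sequence from Proposition~\ref{ext}, and enlarge the images of the $\rho_p$ to $d$-dimensional subspaces $R_p$. This cannot increase any $\dim A_m$, so by Lemma~\ref{lower} the sequence remains extremal. For $p\geq k$ choose $R_p$ arbitrarily. The proof of Theorem~\ref{chain} is complete.

\section{Proof of Theorem~\ref{main}}\label{s5}

Assume that $e\geq n$. Then $k<3\sqrt n$ by Lemma~\ref{num}, and so $LH=kL^2=o(n)$. By (\ref{kappa}), there is an absolute constant $n_1\geq n_0$ such that $\kappa'=1$ for $n\geq n_1$. Thus $c$ equals the absolute constant $c_*=7\kappa+5$. Put
$$
C=\max(2c_*+2,\ n_1),
$$
and assume that $e\geq Cn$. If $n<n_1$, then $d\geq n^2/2$, and (\ref{anick}) applies. So we may assume that $n\geq n_1$, $d<n^2/2$ and $c=c_*$.

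For $2\leq p\leq k-1$, let $I_p$ be the set of $i\in\{1,\dots,n\}$ with $x_p-c<i\leq x_p+c+2$. By (\ref{num}.1), $x_p-x_{p+1}\geq2c+2$ for $p\leq k-2$. Hence the intervals $I_2,\dots,I_{k-1}$ are disjoint, and each lies below the previous one. Define a non-increasing function $f$ on $\{1,\dots,n\}$ by
$$
f(i)=\begin{cases}
3&\text{if $i$ lies above $I_2$,}\\
2p&\text{if $i\in I_p$,}\\
2p+1&\text{if $i$ lies between $I_p$ and $I_{p+1}$, or if $p=k-1$ and $i$ lies below $I_p$.}
\end{cases}
$$
For $1\leq p\leq k-1$, the space $E_p$ is then spanned by the monomials $v_iv_j$ with
\begin{equation}\label{rect}
f(i)\geq2p\quad\text{and}\quad f(j)\leq2p+2.
\end{equation}
Let ${\rm pr}_p:V^2\to E_p$ be the projection along the other monomials.

\begin{lemma}\label{glue}
There is a linear map $\rho:\K^d\to V^2$ such that $({\rm pr}_1\rho,\dots,{\rm pr}_{k-1}\rho)$ is extremal.
\end{lemma}

\begin{proof}
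For $2\leq p\leq k-1$, the space $F_p=E_{p-1}\cap E_p$ is spanned by the $v_iv_j$ with $i\leq x_p+c+2$ and $j>x_p-c$. Therefore
$$
\dim F_p\leq(x_p+c+2)(n-x_p+c)\leq\frac{(n+2c+2)^2}{4}\leq\frac{n^2}4+(2c+2)n\leq d.
$$

Consider the vector space of all sequences of maps $\rho_p:\K^d\to E_p$. By Proposition~\ref{ext} and Lemma~\ref{lower}, the extremal sequences form a non-empty Zariski open subset of it. By the above display, so do the sequences for which both $\rho_{p-1}$ and $\rho_p$, followed by the projection onto $F_p$, are surjective for every $p$. Since $\K$ is infinite, some sequence has both properties.

Two surjections $\K^d\to F_p$ differ by an automorphism of $\K^d$. For $p=2,\dots,k-1$ in turn, we compose $\rho_p$ with such an automorphism, so that $\rho_{p-1}$ and $\rho_p$ have the same projection onto $F_p$. This does not change the images of the $\rho_p$.

By (\ref{rect}), the indices $p$ for which a given monomial belongs to $E_p$ form an interval. Hence all these $\rho_p$ have the same coefficient at this monomial. We take it to be the coefficient of $\rho$. At monomials which lie in no $E_p$, we take the coefficient $0$.
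\end{proof}

Let $c_{rij}$ be the coefficients of the map $\rho$ from Lemma~\ref{glue}. For $\epsilon\in\K^*$, let $A^\epsilon$ be the quadratic algebra with the relations
$$
\sum_{i,j}\epsilon^{f(j)}c_{rij}\,v_iv_j,\qquad1\leq r\leq d.
$$
Write $z_+=\max(z,0)$. In the $p^{\rm th}$ tensor factor of $V^m$, where $m\leq k$, apply the automorphism $v_i\mapsto\epsilon^{(2p-f(i))_+}v_i$. After division by $\epsilon^{2p+2}$, the relations placed in the factors $p$ and $p+1$ become
\begin{equation}\label{deg}
\sum_{i,j}\epsilon^{(2p-f(i))_++(f(j)-2p-2)_+}\,c_{rij}\,v_iv_j,\qquad1\leq r\leq d.
\end{equation}
Thus $\dim A^\epsilon_m$ equals the dimension of $A_m$ for the sequence of maps given by (\ref{deg}).

This sequence depends polynomially on $\epsilon$. By (\ref{rect}), its value at $\epsilon=0$ is $({\rm pr}_p\rho)_p$, which is extremal. By Lemma~\ref{lower}, the sequence is extremal for all but finitely many $\epsilon$. For such a non-zero $\epsilon$, we have $\dim A^\epsilon_m=a_m$ for $m<k$ and $A^\epsilon_k=0$. In particular, $\dim A_2^\epsilon=n^2-d$, so the $d$ relations are linearly independent, and
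$$
H_{A^\epsilon}(t)=\bigl|(1-nt+dt^2)^{-1}\bigr|.
$$
This equality involves only the components of degree at most $k$. Hence, by Lemma~\ref{lower}, it holds on a Zariski open set of relation spaces. The same remark applies when $d\geq n^2/2$. The proof of Theorem~\ref{main} is complete.

\begin{remark}
The hypothesis $e\geq Cn$ serves to keep the intervals $I_p$ disjoint and to ensure that $\dim F_p\leq d$. If $e$ is small compared with $n$, then $x_p$ stays at the same value near $n/2$ for many consecutive $p$. The maps $\rho_p$ built in Section~\ref{s4} then prescribe different coefficients for the same monomials, and Lemma~\ref{glue} does not apply.
\end{remark}

\section{Corollaries on nilpotency and on qudit chains}\label{s6}

For $q\geq2$, put $\phi_q=\frac14\cos^{-2}\frac{\pi}{q+1}$. By (\ref{gs}), an algebra with $n$ generators and $d<\phi_qn^2$ quadratic relations has $A_q\neq0$. At the end of \cite{asy} it is conjectured that $d\geq\phi_qn^2$ relations always suffice for $A_q=0$. Theorem~\ref{main} confirms this once $n$ is at least a constant multiple of $q^2$.

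\begin{corollary}\label{nil}
Let $q\geq2$, $n\geq C(q+1)^2$ and $\phi_qn^2\leq d\leq n^2$. Then a generic quadratic algebra with $n$ generators and $d$ relations satisfies $A_q=0$.
\end{corollary}

\begin{proof}
We have
$$
d-\frac{n^2}4\geq\frac{n^2}4\tan^2\frac\pi{q+1}\geq\frac{n^2}{(q+1)^2}\geq Cn,
$$
so Theorem~\ref{main} applies. Formula (\ref{sine}) is valid whenever $d>n^2/4$, and here $\psi\geq\pi/(q+1)$. Hence one of $a_1,\dots,a_q$ is non-positive.
\end{proof}

Finally, let $\K=\C$ and give $V$ a Hermitian inner product. Consider the Hamiltonian $\sum_{p=1}^{m-1}P_p$ on $V^m$, where $P_p$ is an orthogonal projection of rank $d$ acting on the factors $p$ and $p+1$.

\begin{corollary}\label{qudit}
Let $n\geq n_0$. For almost all choices of $P_1,\dots,P_{m-1}$, the dimension of the space of zero energy states is the coefficient of $t^m$ in $|(1-nt+dt^2)^{-1}|$. If $d\geq n^2/4+Cn$, the same holds for almost all translation invariant choices.
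\end{corollary}

\begin{proof}
Let $R_p\subseteq V^2$ be the range of $P_p$. The kernel of the Hamiltonian is the orthogonal complement of $\sum_pV^{p-1}R_pV^{m-p-1}$, so its dimension is $\dim A_m$. A non-empty Zariski open subset of a product of complex Grassmannians has full measure. It remains to apply Theorems~\ref{chain} and~\ref{main}.
\end{proof}

\end{document}
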